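\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ns}{\langle\!\langle s\rangle\!\rangle}

\begin{document}

\title{Lengths of boundary slopes of surfaces with the $n$--plane property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact, orientable, irreducible $3$--manifold bounded by one incompressible torus. We show that, for every $n$, the slope of an immersed essential surface with the $n$--plane property has length at most $\exp(Cn^2\log n)$. We also construct a hyperbolic $M$ in which such surfaces realize all slopes of length up to $\exp(n^{3/2-o(1)})$. For hyperbolic $M$, the Dehn filling along a long slope $s$ has cubical dimension at least $(\log|s|)^{1/2-o(1)}$. In our example it has cubical dimension at most $(\log|s|)^{2/3+o(1)}$.
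\end{abstract}

\keywords{3--manifold, immersed surface, $n$--plane property, boundary slope, cubical dimension}
\maketitle

\section{Introduction}

A \emph{knot manifold} is a compact, connected, orientable, irreducible $3$--manifold $M$ bounded by one incompressible torus. Hatcher \cite{Ha} proved that the embedded essential surfaces in a knot manifold have only finitely many boundary slopes. Immersed essential surfaces may have infinitely many \cite{B,Ma,O}, so one asks how complicated a surface has to be in order to have a given slope. Hass, Rubinstein and Wang \cite{HRW} treated this question in terms of the genus. We put no restriction on the genus, and look instead at how the surface crosses itself.

A properly immersed compact surface in $M$ is \emph{essential} if it is $\pi_1$--injective and none of its essential arcs is homotopic into $\partial M$ relative to its endpoints. It \emph{has slope} $s$ if its boundary is nonempty and every boundary curve represents a nonzero multiple of $s$. Suppose that the lifts of its universal cover to $\widetilde M$ are embeddings, and call their images \emph{planes}. The surface has the \emph{$n$--plane property} if no $n$ distinct planes intersect pairwise. The case $n=4$ appears in the rigidity theorem of Hass and Scott \cite{HS}, and general $n$ was studied by Rubinstein and Sageev \cite{RS}.

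Li \cite{Li} extended Hatcher's theorem to surfaces which have the $4$--plane property and are embedded along their boundaries, provided that $M$ contains no closed nonperipheral incompressible surface. His proof passes to a limit lamination and gives no bound on the slopes. Our first theorem holds for every $n$ and every $M$, and it is effective. Given a triangulation of $M$, let $|s|$ be the least number of edges in a closed edge path in $\partial M$ that represents $s$.

\begin{thm}\label{T1}
There is an absolute constant $C$ with the following property. Let $M$ be a knot manifold triangulated with $t$ tetrahedra, and let $n\ge2$. If an essential surface in $M$ has slope $s$ and has the $n$--plane property, then
\[
\log|s|\le C\,t\,n^2\log n .
\]
In particular, such surfaces have only finitely many slopes.
\end{thm}

The \emph{cubical dimension} of a manifold is the least dimension of a CAT(0) cube complex on which its fundamental group acts freely. It is finite for closed hyperbolic $3$--manifolds, by work of Kahn--Markovic \cite{KM} and Bergeron--Wise \cite{BW}. Under the same hypothesis on closed surfaces, Li showed that only finitely many Dehn fillings $M(s)$ admit nonpositive cubings. Kropholler and O'Donnell \cite{KO} used his work to find hyperbolic $3$--manifold groups with no geometric action on a $3$--dimensional CAT(0) cube complex. They record Walsh's question of whether the dimension needed is unbounded. The proof of Theorem~\ref{T1} gives a rate of growth.

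\begin{thm}\label{T2}
For every triangulated knot manifold $M$ there is $c>0$ such that, if $|s|$ is large and the core of the filling is not null-homotopic in $M(s)$, then $M(s)$ has cubical dimension at least
\[
c\left(\frac{\log|s|}{\log\log|s|}\right)^{1/2}.
\]
If $M$ is hyperbolic, this applies to all but finitely many slopes.
\end{thm}

The next theorem shows that a fractional power of $\log|s|$ is the right scale for these bounds.

\begin{thm}\label{T3}
There are a triangulated hyperbolic knot manifold $M$ and a constant $C$ such that, for all but finitely many slopes $s$, the following hold with some
\[
n\le(\log|s|)^{2/3}\exp\bigl(C\sqrt{\log\log|s|}\,\bigr).
\]
\begin{enumerate}
\item There is an essential surface of slope $s$ in $M$ which has the $n$--plane property and is embedded along its boundary.
\item The group $\pi_1M(s)$ acts freely and cocompactly on a CAT(0) cube complex of dimension at most $n$.
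\end{enumerate}
\end{thm}

For this $M$, the number of slopes of surfaces with the $n$--plane property lies between $\exp(n^{3/2-o(1)})$ and $\exp(n^{2+o(1)})$. We have not been able to close the gap between the two exponents. We also do not know whether Theorem~\ref{T3} holds for every hyperbolic knot manifold.

To prove Theorem~\ref{T1}, we replace the weights of a branched surface by $O(n^2)$ numbers on each triangle, which count the half-spaces that can be covered by a system of chains. These numbers are variants of the invariants of Greene and Kleitman \cite{GK}, whose description by generic matrices goes back to Gansner \cite{Ga}. They satisfy the three-term relations of a valuated matroid \cite{DW}; compare the octahedron recurrence for hives \cite{KTW,Ka}. In place of Hatcher's intersection number we use the skew form of Fock and Goncharov \cite{FG}. Lemma~\ref{L:tet} and Proposition~\ref{P:orth} are linear versions of the symplectic properties of the gluing equations for $\mathrm{PGL}(N,\mathbb C)$, due to Garoufalidis--Zickert \cite{GZ} and Guilloux \cite{Gu}, and we prove them in the form needed. This occupies sections \ref{S2}--\ref{S4}.

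Theorem~\ref{T3} is proved in sections \ref{S5} and \ref{S6}, independently of the rest. Section~\ref{S5} uses an explicit $3$--dimensional form of relative strict hyperbolization \cite{CD,DJW,Be}. We refer to \cite{BH} for standard facts about nonpositive curvature.

\section{Chains of half-spaces}\label{S2}

Let $X$ be a CAT(0) cube complex of dimension at most $n$, and put $N=4n$. A \emph{half-space} is a component of the complement of a hyperplane. Half-spaces and their complements are convex. We order the half-spaces by inclusion. The \emph{width} of a finite poset is the largest size of an antichain. By Dilworth's theorem, it is also the least number of chains that partition the poset.

For any point $x\in X$, let $U(x)$ be the set of half-spaces containing $x$. For a finite set $Y\subset X$, let $Q(Y)$ be the finite set of half-spaces that contain some but not all points of $Y$.

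\begin{lemma}\label{L:width}
Each set $U(x)\setminus U(y)$ has width at most $n$. If $|Y|\le4$, or if $Y$ lies on a geodesic, then $Q(Y)$ has width at most $N$.
\end{lemma}

\begin{proof}
Two members of $U(x)\setminus U(y)$ intersect and do not cover $X$. If they are incomparable, their hyperplanes therefore cross. At most $n$ hyperplanes cross pairwise.

If $Y=\{x_i:i\in\Z/4\}$, then $Q(Y)$ is the union of the four sets $U(x_i)\setminus U(x_{i+1})$. If $Y$ lies on the geodesic from $x$ to $y$, then $Q(Y)\subset U(x)\,\triangle\,U(y)$ by convexity.
\end{proof}

For $x_1,\dots,x_N\in X$ and a finite set $Q$ of half-spaces, put
\[
F_Q(x_1,\dots,x_N)=\max|C_1\cup\dots\cup C_N|-\frac1N\sum_{i=1}^N|Q\cap U(x_i)|,
\]
where $C_i$ ranges over the chains in $Q\cap U(x_i)$, including the empty one. Let $F(x_1,\dots,x_N)$ be the value for $Q=Q(\{x_1,\dots,x_N\})$. The function $F$ is symmetric, and it is invariant under automorphisms of $X$.

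\begin{lemma}\label{L:local}
If $Q$ contains $Q(\{x_1,\dots,x_N\})$ and has width at most $N$, then
\[
F_Q(x_1,\dots,x_N)=F(x_1,\dots,x_N).
\]
\end{lemma}

\begin{proof}
Members of $Q$ that contain no $x_i$ play no role. Let $I$ be the set of members that contain every $x_i$. They add $|I|$ to the subtracted term and at most $|I|$ to the maximum. So it suffices to show that if $D$ is a union of chains $C_i\subset Q\cap U(x_i)$, then so is $D\cup I$.

Adjoin pairwise incomparable minimal elements $z_1,\dots,z_N$ to $Q$, with $z_i<h$ if and only if $x_i\in h$. Consider an antichain in $D\cup I\cup\{z_1,\dots,z_N\}$. If it meets $I$, it contains no $z_i$, so it lies in $Q$. If it misses $I$, it lies in the union of the $N$ chains $\{z_i\}\cup C_i$. In both cases it has at most $N$ elements. By Dilworth's theorem, $N$ chains partition $D\cup I\cup\{z_1,\dots,z_N\}$. Each of them contains exactly one $z_i$, and its other elements lie in $U(x_i)$.
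\end{proof}

We record two estimates. If $y,x_1,\dots,x_N$ lie on a geodesic, then
\begin{equation}\label{E:lip}
|F(y,x_2,\dots,x_N)-F(x_1,x_2,\dots,x_N)|\le2\,|U(y)\,\triangle\,U(x_1)| .
\end{equation}
Indeed, both values can be computed with the same $Q$, and a chain in $U(x_1)$ can be intersected with $U(y)$, or conversely. Next, for any $x$ and $y$,
\begin{equation}\label{E:grow}
F(y,x,\dots,x)\ge\frac{|U(y)\setminus U(x)|}{2n}.
\end{equation}
To see this, let $a=|U(y)\setminus U(x)|$ and $a'=|U(x)\setminus U(y)|$. One chain covers at least $a/n$ elements of the first set, and $N-1$ chains cover the second. The subtracted term is at most $a/N+a'$.

A \emph{weighted point} $e$ is a nonempty finite subset of $X$ with a real number $o_e(x)$ attached to each $x\in e$. An ordinary point is given the number $0$. We extend $F$ by
\[
F(e_1,\dots,e_N)=\max_{x_i\in e_i}\Bigl(F(x_1,\dots,x_N)+\sum_i o_{e_i}(x_i)\Bigr).
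\]
Let $\Delta_k$ be the set of vectors $a=(a_0,a_1,a_2,a_3)$ of nonnegative integers with sum $k$, and let $\ep_0,\dots,\ep_3$ be the standard basis. For a function $f$ on $\Delta_N$ and for $b\in\Delta_{N-2}$, write $f_{ij}=f(b+\ep_i+\ep_j)$ and
\[
A_b=f_{01}+f_{23},\qquad B_b=f_{02}+f_{13},\qquad C_b=f_{03}+f_{12}.
\]

\begin{definition}
A linear space $E$ of real functions on $\Delta_N$ is \emph{admissible} if it is spanned by integer functions of absolute value at most $N$ and, for each $b\in\Delta_{N-2}$, two of the linear forms $A_b,B_b,C_b$ agree on all of $E$.
\end{definition}

There are only finitely many admissible spaces for a given $N$.

\begin{proposition}\label{P:adm}
Let $e_0,\dots,e_3$ be weighted points such that $Q=Q(e_0\cup\dots\cup e_3)$ has width at most $N$. Then the function
\[
f(a)=F(e_0^{a_0},e_1^{a_1},e_2^{a_2},e_3^{a_3})
\]
lies in an admissible space. Here exponents denote repetition.
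\end{proposition}

\begin{proof}
Give each $h\in Q$ a weight $w(h)>0$. For weighted points $e'_1,\dots,e'_N$ chosen from $e_0,\dots,e_3$, let $F_w(e'_1,\dots,e'_N)$ be the maximum of
\begin{equation}\label{E:lin}
\sum_{i=1}^N\Bigl(w(C_i)+o_{e'_i}(x_i)-\frac1N\,w(Q\cap U(x_i))\Bigr)
\end{equation}
over all $x_i\in e_i'$ and all pairwise disjoint chains $C_i\subset Q\cap U(x_i)$. By Lemma~\ref{L:local}, $F_w=F$ when $w\equiv1$.

We express $F_w$ as the degree of a determinant. Consider the integral domain of finite sums $\sum p_r\tau^r$, where $r\in\R$ and the $p_r$ are integer polynomials in independent indeterminates. The degree of such a sum is the largest $r$ with $p_r\ne0$. Our rows have entries indexed by $Q\sqcup\{1,\dots,N\}$.

For $h\in Q$, the row $R_h$ has $\tau^{-w(h)}$ in column $h$, indeterminates in the columns $h'>h$ and $1,\dots,N$, and zeros elsewhere. A \emph{row for} $e$ is a sum
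\[
\sum_{x\in e}\tau^{\,o_e(x)-w(Q\cap U(x))/N}R_x,
\]
where $R_x$ has indeterminates in the columns $Q\cap U(x)$ and $1,\dots,N$, and zeros elsewhere. No indeterminate is used twice, even in two rows for the same $e$.

Expand the determinant of the rows $R_h$ together with one row for each $e_i'$. A nonzero term is given by a choice of points $x_i\in e_i'$ and a bijection from rows to columns. Start at the row for $e'_i$ and go to its column. If that column is some $h\in Q$, go on to the column of $R_h$, and so on. This traces a chain $C_i\subset Q\cap U(x_i)$ and ends in one of the columns $1,\dots,N$. The chains are disjoint. The remaining rows $R_h$ must use their diagonal entries, because a permutation of a finite poset which moves each element weakly upwards is the identity. Every system of disjoint chains arises in this way, and different terms have different monomials. Hence the degree of the determinant is $F_w(e_1',\dots,e_N')-w(Q)$.

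Now fix $b\in\Delta_{N-2}$. Let $[ij]$ be the determinant of the rows $R_h$, a fixed collection of $b_l$ rows for each $e_l$, and two of four further rows, those for $e_i$ and $e_j$. The Pl\"ucker relation
\[
[01][23]-[02][13]+[03][12]=0
\]
forces two of its three terms to have the same degree. So two of $A_b,B_b,C_b$ are equal for the function $f$ defined by $F_w$. This holds for all values of the parameters $w(h)>0$ and $o_{e_l}(x)$.

Each $f(a)$ is a maximum of finitely many linear forms \eqref{E:lin} in these parameters. Thus the given parameters, with $w\equiv1$, lie in the closure of an open set on which $f$ depends linearly on the parameters. Let $E$ be the image of that linear map. It contains the given $f$ by continuity. An open set is not covered by three proper subspaces, so for each $b$ two of $A_b,B_b,C_b$ agree on $E$. Finally, the coefficient of $w(h)$ in \eqref{E:lin} lies in $\frac1N\Z\cap[-1,1]$, and that of $o_{e_l}(x)$ is an integer between $0$ and $N$. So $E$ is admissible.
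\end{proof}

\section{A linear form of Hatcher's trick}\label{S3}

For $x,y,z\in\R^2$, let $x\wedge y$ be the determinant, and put
\[
[x,y,z]=x\wedge y+y\wedge z+z\wedge x=(y-x)\wedge(z-x).
\]
We regard $\Delta_N$ as a set of points in a tetrahedron with vertices $0,1,2,3$. The face $ijk$ opposite to $l$ consists of the points with $a_l=0$. For $f\colon\Delta_N\to\R^2$, define
\[
\omega(i,j,k)=\sum_{b\in\Delta_{N-2},\ b_l=0}[f_{jk},f_{ik},f_{ij}].
\]
This is alternating in $i,j,k$, and it depends only on the values of $f$ on the face.

\begin{lemma}\label{L:tet}
If both coordinates of $f$ lie in one admissible space, then the sum of $\omega$ over the oriented boundary of the tetrahedron is zero.
\end{lemma}

\begin{proof}
For each $b\in\Delta_{N-2}$, expanding the twelve terms on either side gives
\[
[f_{23},f_{13},f_{12}]-[f_{23},f_{03},f_{02}]+[f_{13},f_{03},f_{01}]-[f_{12},f_{02},f_{01}]=[A_b,B_b,C_b].
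\]
The right side vanishes, since two of its entries are equal. Sum over $b$, and number the brackets on the left by $l=0,\dots,3$. Those with $b_l=0$ give the sum in the lemma.

The other brackets have $b=c+\ep_l$ with $c\in\Delta_{N-3}$. For fixed $c$, put $p_i=f(c+(1,1,1,1)-\ep_i)$. The four brackets belonging to $c$ contribute
\[
[p_1,p_2,p_3]-[p_0,p_2,p_3]+[p_0,p_1,p_3]-[p_0,p_1,p_2]=0.\qedhere
\]
\end{proof}

Let $M$ be a knot manifold with $t$ tetrahedra, let $P=\pi_1\partial M$, and let $T\subset\widetilde M$ be the boundary plane stabilized by $P$. Choose one lift $\tau\subset T$ of each triangle of $\partial M$, by lifting a spanning tree of the dual graph. Cone $T$ to a point $\infty$.

The tetrahedra of $M$ and the chosen cones $\infty\tau$ form a collection of at most $5t$ tetrahedra, whose faces come in pairs. A pair is either two copies of a triangle of $M$, or is of the form $(\infty,x,y)$, $(\infty,\gamma x,\gamma y)$ with $\gamma\in P$. Fix an admissible space $E_\sigma$ for each tetrahedron $\sigma$ in the collection.

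\begin{definition}
Let $\phi\colon P\to\R$ be a homomorphism, let $v\in\R^{N-1}$, and put $v_0=v_N=0$. The pair $(\phi,v)$ is \emph{realized} if there are functions $f_\sigma\in E_\sigma$ that agree on the pairs of faces of the first kind, and satisfy
\begin{equation}\label{E:match}
f_{(\infty,\gamma x,\gamma y)}(a)=f_{(\infty,x,y)}(a)+\phi(\gamma)\,v_{a_0}
\end{equation}
on the pairs of the second kind. Here $a_0$ is the coordinate belonging to $\infty$.
\end{definition}

\begin{proposition}\label{P:orth}
If $(\phi,v)$ and $(\phi',v')$ are realized, and $\phi$ and $\phi'$ are linearly independent, then
\[
\sum_{i=1}^N(v_i-v_{i-1})(v'_i-v'_{i-1})=0 .
\]
\end{proposition}

\begin{proof}
Combine the two solutions into $\R^2$--valued functions $f_\sigma$. Put
\[
\eta_i(\gamma)=(\phi(\gamma)v_i,\ \phi'(\gamma)v_i'),\qquad \delta_i=\eta_i-\eta_{i-1}.
\]
Extend the functions to all the cones by $f_{\infty(\gamma\tau)}=f_{\infty\tau}+\eta_{a_0}(\gamma)$. By \eqref{E:match}, they agree on common faces. So $\kappa(x,y)=\omega(\infty,x,y)$ is a $1$--cochain on $T$. For a vertex $x$ of $T$, let $g_i(x)$ be the value at the point of the edge $\infty x$ with $a_0=i$. Then $g_i(\gamma x)=g_i(x)+\eta_i(\gamma)$.

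Number $\infty,x,y$ as $0,1,2$. When we apply $\gamma$, a bracket $[f_{12},f_{02},f_{01}]$ with $b_0=i-1$ changes by $\delta_i(\gamma)\wedge(f_{01}-f_{02})$. For fixed $i$ these changes telescope, and we get
\begin{equation}\label{E:shift}
\kappa(\gamma x,\gamma y)-\kappa(x,y)=\sum_{i=1}^{N-1}\delta_i(\gamma)\wedge\bigl(g_i(x)-g_i(y)\bigr).
\end{equation}
Thus the coboundary $d\kappa$ descends to $\partial M$. Add the identities of Lemma~\ref{L:tet} over our collection of tetrahedra, oriented coherently. The triangles of $M$ cancel, so $d\kappa$ vanishes on the fundamental class of $\partial M$.

Let $\alpha,\beta$ be a basis of $P$, and let $p,q$ be edge paths in $T$ from $x$ to $\alpha x$ and $\beta x$. The loop $p+\alpha q-\beta p-q$ bounds a $2$--chain which projects to a cycle in $\partial M$. So $\kappa$ vanishes on this loop. By \eqref{E:shift},
\[
\sum_{i=1}^{N-1}\bigl(\delta_i(\alpha)\wedge\eta_i(\beta)-\delta_i(\beta)\wedge\eta_i(\alpha)\bigr)=0 .
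\]
The left side is the product of $\phi(\alpha)\phi'(\beta)-\phi(\beta)\phi'(\alpha)\ne0$ and
\[
\sum_{i=1}^{N-1}\bigl((v_i-v_{i-1})v_i'+(v_i'-v_{i-1}')v_i\bigr)=\sum_{i=1}^N(v_i-v_{i-1})(v'_i-v'_{i-1}).\qedhere
\]
\end{proof}

\begin{proposition}\label{P:height}
Let $\phi\colon P\to\Z$ be onto, with kernel generated by $s$. If $(\phi,v)$ is realized for some $v\ne0$, then $\log|s|=O(tN^2\log N)$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Choose a basis $\alpha,\beta$ of $P$ represented by simple closed edge paths. For example, take the cycles determined by the two edges that remain after removing a spanning tree and a disjoint dual spanning tree. Then $|s|=O(t)\cdot(|\phi(\alpha)|+|\phi(\beta)|)$, and we may assume that $\phi(\alpha)\phi(\beta)\ne0$. Each $\gamma$ in \eqref{E:match} is represented by a loop passing through each triangle at most once, so its coordinates in this basis are $O(t)$.

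For $\xi\in\R$, define $\phi_\xi$ by $\phi_\xi(\alpha)=\xi$ and $\phi_\xi(\beta)=1$. Write each $f_\sigma$ in terms of the integer functions that span $E_\sigma$. Then $(\phi_\xi,v)$ is realized if and only if
\[
Az+(B_0+\xi B_1)v=0
\]
has a solution $z$, for certain integer matrices $A,B_0,B_1$ with $O(tN^2)$ rows. Each column of $A$ has $O(N^2)$ nonzero entries, all of size $O(N)$. The matrices $B_0$ and $B_1$ have $N-1$ columns, and their entries have size $O(t)$. After deleting columns, we may assume that the columns of $A$ are independent. So the matrix $(A\mid B_0+\xi B_1)$ has a nonzero kernel exactly when $(\phi_\xi,v)$ is realized for some $v\ne0$.

The form in Proposition~\ref{P:orth} is positive definite, so this happens for at most $N-1$ values of $\xi$. Hence some minor $D(\xi)$ that uses all the columns is a nonzero integer polynomial. It vanishes at $\phi(\alpha)/\phi(\beta)$.

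By Hadamard's inequality, $|D|\le\exp(O(tN^2\log N))$ on the complex unit circle, and therefore the coefficients of $D$ satisfy the same bound. The coprime integers $\phi(\alpha)$ and $\phi(\beta)$ divide the lowest and the highest nonzero coefficient respectively.
\end{proof}

\section{Boundary slopes}\label{S4}

We keep the notation of section~\ref{S3}. Theorems \ref{T1} and \ref{T2} are both consequences of the following statement.

\begin{theorem}\label{T:action}
Let $\pi_1M$ act on a CAT(0) cube complex $X$ of dimension at most $n$, where $n\ge2$. If a slope $s\in P$ fixes a point and $P$ does not, then $\log|s|\le Ctn^2\log n$ for an absolute constant $C$.
\end{theorem}

\begin{proof}
Let $\phi\colon P\to\Z$ be onto with kernel $\langle s\rangle$, and choose $c\in P$ with $\phi(c)=1$. Every automorphism of a finite-dimensional CAT(0) cube complex is semisimple \cite{Br}. The fixed set of $s$ is closed, convex and $c$--invariant, and $c$ fixes none of its points. So it contains an axis of $c$. Choose $x_0$ on this axis and put $x_j=c^jx_0$. Then $\gamma x_j=x_{j+\phi(\gamma)}$ for $\gamma\in P$. By convexity,
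\begin{equation}\label{E:axis}
|U(x_j)\setminus U(x_0)|=j\,|U(x_1)\setminus U(x_0)|\ge j\qquad(j\ge0),
\end{equation}
where the inequality holds because distant points are strictly separated by a hyperplane.

Map the vertices of $\widetilde M$ equivariantly to $X$, sending the vertices of $T$ into $\{x_j\}$. By Lemma~\ref{L:width} and Proposition~\ref{P:adm}, each tetrahedron $\sigma$ of $M$ gets a function $f_\sigma$ in an admissible space. These functions agree on common faces. We will place at $\infty$ a weighted point which is almost invariant under $P$.

For $\epsilon>0$, $J\in\R$, and a list $y$ of $N-i$ points from $\{x_j\}$, put
\[
\Psi_y(J)=\max_{j_1,\dots,j_i\in\Z}\Bigl(F(x_{j_1},\dots,x_{j_i},y)-\epsilon\sum_{l=1}^i(j_l-J)^2\Bigr).
\]
The maximum exists by \eqref{E:lip}. In the rest of this proof, implied constants may depend on the action and on the lists, but not on $\epsilon$ or $J$. We have:
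\begin{enumerate}
\item[(a)] $\Psi_{\gamma y}(J)=\Psi_y(J-\phi(\gamma))$ for $\gamma\in P$, by the invariance of $F$.
\item[(b)] $\Psi_y-\Psi_{y'}=O(1)$ if $y$ and $y'$ have the same length, by \eqref{E:lip}.
\item[(c)] $\Psi_y(J)+N\epsilon J^2$ is convex, being a maximum of convex functions.
\item[(d)] If $i=1$, then $\Psi_y(J)\ge J/(2n)-O(1)$ for integers $J\ge0$, by \eqref{E:lip}, \eqref{E:grow} and \eqref{E:axis}.
\end{enumerate}
Let $\mathcal Y$ be the finite set of lists of length at most $N$ formed from the images of the vertices of a chosen triangle $\tau$. Fix $y_0\in\mathcal Y$ of length $N-1$. For $J\in\Z$, let $D_y(J)=\Psi_y(J+1)-\Psi_y(J)$.

\begin{claim*}
For every large integer $r$ there are $\epsilon>0$ and $J\in\Z$ such that $D_{y_0}(J)\ge1/(4n)$ and each $D_y$ with $y\in\mathcal Y$ varies by at most $1/r$ on $[J-r,J+r]$.
\end{claim*}

\begin{proof}[Proof of the claim]
By (a) and (b), $D_y=O(1)$. By (c), $D_y(J+1)-D_y(J)\ge-2N\epsilon$. So the total variation of $D_y$ on an interval of length $H$ is $O(1+\epsilon H)$. For $H\ge r$, the variation on $[J-r,J+r]$, averaged over $0\le J<H$, is thus $O(r\epsilon+r/H)$. If $\epsilon$ is small and $H$ is large, the second condition fails for at most a proportion $1/r$ of these $J$.

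With $\epsilon$ fixed and $H$ large, (d) shows that the average of $D_{y_0}$ over $0\le J<H$ is at least $1/(3n)$. Since $D_{y_0}=O(1)$, the first condition holds for a proportion of these $J$ that is bounded below independently of $r$. So some $J$ satisfies both.
\end{proof}

Take such $\epsilon$ and $J$. If the vertices of a chosen triangle $\tau$ map to $p_1,p_2,p_3$, set
\[
f_{\infty\tau}(a)=\Psi_{y}(J),\qquad y=(p_1^{a_1},p_2^{a_2},p_3^{a_3}).
\]
These maxima are all attained on a finite set of the points $x_j$. We make that set a weighted point by attaching $-\epsilon(j-J)^2$ to $x_j$. All the points involved lie on a geodesic, so $f_{\infty\tau}$ lies in an admissible space by Proposition~\ref{P:adm}. On $\tau$ it agrees with the function coming from $M$.

If $y,y'\in\mathcal Y$ have the same length, then summing $D_y-D_{y'}$ over $r$ consecutive integers and using (b) gives $D_y(J)-D_{y'}(J)=O(1/r)$. Put $v_i=-D_y(J)$ for one $y\in\mathcal Y$ of length $N-i$. Then $v_0=0$ by definition, and $v_N=0$ by (a). Moreover $v=O(1)$ and $v_1\le-1/(4n)$. By (a) and the claim, the equations \eqref{E:match} hold with errors $O(1/r)$.

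Let $r\to\infty$ along a subsequence on which all the admissible spaces are constant and $v$ converges. The limit of $v$ is nonzero. The image of a linear map of finite-dimensional spaces is closed, so the limiting pair $(\phi,v)$ is realized exactly. Proposition~\ref{P:height} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The planes form a locally finite family, and each of them separates $\widetilde M$. Sageev's construction \cite{S1,CN} gives an action of $\pi_1M$ on a CAT(0) cube complex whose dimension is the largest number of pairwise crossing planes. This is at most $n-1$. A point of $\widetilde M$ lying on no plane determines a vertex, and the combinatorial distance between two such vertices is the number of planes separating the points.

Since the surface is essential, a plane meets $T$ in at most one line. Such lines exist, they fall into finitely many $P$--orbits, and each is invariant under a nonzero power of $s$. Let $x\in T$ lie on none of them. The number of planes separating $x$ from $s^jx$ is bounded, while the number separating $x$ from $\gamma x$ is unbounded as $\gamma$ ranges over $P$. So $s$ has a fixed point and $P$ has none, and Theorem~\ref{T:action} applies.
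\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
A free action of $\pi_1M(s)$ in dimension at most $n$ gives an action of $\pi_1M$. In it $s$ acts trivially, and $P$ has no fixed point because the core is nontrivial. By Theorem~\ref{T:action}, $n^2\log n\ge\log|s|/(Ct)$, which gives the bound. If $M$ is hyperbolic, Thurston's Dehn surgery theorem \cite{Th} says that, for all but finitely many $s$, the manifold $M(s)$ is hyperbolic and the core is a closed geodesic.
\end{proof}

\section{Hyperbolization}\label{S5}

In this section we reduce Theorem~\ref{T3} to the construction of certain immersed normal surfaces, which need not be $\pi_1$--injective.

Let $W$ be a compact, connected, oriented $3$--manifold with torus boundary and a simplicial triangulation. Let $P=\pi_1\partial W$, and let $T$ be the universal cover of $\partial W$. Let $S\to W$ be a proper immersion of a compact co-oriented surface which is a union of normal disks. The \emph{cells over} a simplex $\sigma$ are the components of its preimage in $S$. They are points, arcs or disks. A cell $u$ over $\sigma$ has a \emph{positive side} $u^+$, which is a nonempty proper subset of the vertices of $\sigma$. For each simplex $\tau\supset\sigma$, the cell $u$ is a face of exactly one cell over $\tau$.

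Let $s$ be a slope, and let $\phi\colon P\to\Z$ be onto with kernel $\langle s\rangle$. There is a function $\psi\colon T\to\R$, integral on vertices and linear on simplices, such that $\psi(\gamma x)=\psi(x)+\phi(\gamma)$ and every half-integer level set is a single line. Indeed, take any integer cocycle representing $\phi$. One component of its dual normal curve is by itself dual to $\phi$. That component crosses each edge in one direction only, so it is the dual curve of a cocycle, and we let $\psi$ be a primitive of this cocycle.

We say that $S$ has \emph{straight boundary of slope} $s$ if $\partial S\ne\emptyset$ and, for one such $\psi$, each component of $\partial S$ maps homeomorphically to a curve normally isotopic to the image of these lines.

\begin{definition}
A \emph{pair} is an ordered pair of cells over the same simplex. Two pairs $(u,u')$ and $(v,v')$ are \emph{adjacent} if $v$ is a face of $u$ and $v'$ is a face of $u'$, or conversely. They are also adjacent if all four cells lie in $\partial S$ and both pairs come from one ordered pair of lifts of components of $\partial S$ to $T$.

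We write $u\preceq u'$ if $v^+\subset v'^+$ for every pair $(v,v')$ joined to $(u,u')$ by a sequence of adjacencies. Two cells are \emph{comparable} if $u\preceq u'$ or $u'\preceq u$. The surface $S$ has \emph{width at most} $n$ if the cells over each simplex can be divided into at most $n$ classes of pairwise comparable cells.
\end{definition}

\begin{proposition}\label{P:hyp}
For each $W$ there is a hyperbolic knot manifold $M$, with an identification $\partial M=\partial W$, that has the following property. Suppose that $S\to W$ has straight boundary of slope $s$ and width at most $n$. Then:
\begin{enumerate}
\item $M$ contains an essential surface of slope $s$ which has the $(n+1)$--plane property and is embedded along its boundary.
\item Unless $s$ lies in a finite set depending only on $M$, the group $\pi_1M(s)$ acts freely and cocompactly on a CAT(0) cube complex of dimension at most $n+3$.
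\end{enumerate}
\end{proposition}

We build $M$ from copies of one polyhedron.

\begin{lemma}\label{L:poly}
There is a compact right-angled hyperbolic polyhedron $R$ whose faces are colored $0,1,2,3$, so that adjacent faces have different colors and exactly one vertex lies on faces of colors $0,1,2$.
\end{lemma}

\begin{proof}
Truncate one vertex of a dodecahedron. The resulting cubic graph has one triangle and no $4$--cycle. By Brooks' theorem, its vertices have a proper coloring by $0,1,2$. Cone off each nontriangular face with a new vertex of color $3$. This gives a triangulation of the sphere with exactly one triangle colored $0,1,2$.

Two faces of the truncated dodecahedron meet in at most an edge, no face has a chord, and every path of length two lies in a face. It follows that the triangulation is flag and that all its $4$--cycles have chords. By Andreev's theorem \cite{An}, such a triangulation is dual to a compact right-angled hyperbolic polyhedron.
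\end{proof}

Let $Z$ be the barycentric subdivision of $W$, with its boundary coned to a point $o$. This is a flag complex. Give the barycenter of a $k$--simplex the color $k$, and give $o$ the color $3$. Take a copy of $R$ for each tetrahedron of $Z$. Whenever two tetrahedra share the triangle that omits the color $i$, glue their copies of $R$ by the identity along all the faces of color $i$. Call the result $H$.

There is a map $q\colon H\to Z$ whose $i$th barycentric coordinate on $R$ is proportional to the distance to the union of the faces of color $i$. It takes open $k$--cells into open $k$--simplices, and it identifies the link of each vertex $z$ with the link of $q(z)$. By Lemma~\ref{L:poly}, only one vertex maps to $o$. Let $M$ be the complement of a small open ball around that vertex. It is a compact, connected, orientable $3$--manifold, and its boundary is identified with $\partial W$.

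Let $\Lambda<\pi_1M$ be either the trivial group or the normal closure $\ns$. In the second case we assume that $\Lambda\cap P=\langle s\rangle$. Let $H_\Lambda\to H$ be the branched cover obtained by coning off each boundary component of the corresponding cover of $M$. The space $H_\Lambda$ is simply connected, and its links are all-right flag complexes, so it is CAT($-1$). No edge joins two cone points.

We can also divide each copy of $R$ into cubes, one at each vertex. The link of a new vertex is either the triangulation of Lemma~\ref{L:poly} or the suspension of a cycle of length at least four. So $H_\Lambda$ is also a $3$--dimensional CAT(0) cube complex. Unless stated otherwise, vertices and edges refer to the original cell structure.

\begin{lemma}
$M$ is a hyperbolic knot manifold.
\end{lemma}

\begin{proof}
Take $\Lambda=1$. Projection along geodesics towards a cone point retracts $\widetilde M$ onto a boundary component. So the boundary components are planes, and $\partial M$ is incompressible. It follows that $\widetilde M$ is homotopy equivalent to $H_1$. Thus $M$ is aspherical, and hence irreducible by the Poincar\'e conjecture, as proved by Perelman.

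Only the cone points have nontrivial stabilizers, and these are the conjugates of $P$. Fixed sets are convex, so a nontrivial element fixes at most one point. In particular $P$ is its own normalizer. A subgroup $\Z^2$ cannot act freely: it would then translate along a common axis with nondiscrete orbits, whereas the action is properly discontinuous away from the cone points. So it contains a nontrivial elliptic element, and it fixes that element's cone point. Hence every $\Z^2$ subgroup is peripheral, and $M$ is not the twisted $I$--bundle over the Klein bottle. Thurston's hyperbolization theorem \cite{Th} applies.
\end{proof}

Now let $S$ be as in Proposition~\ref{P:hyp}. Subdivide it barycentrically and cone off each boundary circle, to get a closed surface $\widehat S$. Sending a cell over $\sigma$ to the barycenter of $\sigma$ defines a simplicial map $\widehat S\to Z$.

The link of a cell $u$ over $\sigma$ embeds as a full subcomplex of the link of that barycenter. To see this, note that $u$ has one neighbor over each proper face of $\sigma$ that it meets, and one over each simplex properly containing $\sigma$. Two of these are incident exactly when their simplices are. If $u\subset\partial S$, the cone point is a further neighbor, and it is joined exactly to the neighbors in $\partial S$. Similarly, each level line of $\psi$ gives a full subcomplex of the barycentric subdivision of $T$, and its image is full in $T/\langle s\rangle$.

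The fiber product of $\widehat S\to Z$ and $q$ is a closed surface, made of faces of $R$, with the same links as $\widehat S$. Its part over $M$ is a compact surface immersed in $M$. A \emph{sheet} is a component of the pullback of this surface to the cover of $M$ given by $\Lambda$, with each boundary component coned off.

The map from a sheet to $H_\Lambda$ embeds links as full subcomplexes, and this remains true after the cubical subdivision. So it is a local isometry of cube complexes, and hence an embedding onto a convex subcomplex. A sheet is connected and co-oriented, so it separates $H_\Lambda$ into two connected open sides, positive and negative.

\begin{lemma}\label{L:sheets}
Among any $n+1$ sheets there are two which either meet in at most a cone point or have nested positive sides.
\end{lemma}

\begin{proof}
Suppose that no two satisfy the first alternative. By the Helly property for convex subcomplexes, all the sheets have a common point, and hence a common vertex $z$.

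Suppose that $z$ is a cone point. By convexity, any two of the sheets share an edge at $z$, so their links at $z$ intersect. These links are level curves of $\psi$. The lowest and the highest pass through a common simplex, and therefore so do all the others. Thus all the sheets share an edge at $z$, and we replace $z$ by its other end.

Each sheet now determines a cell over the simplex with barycenter $q(z)$. Two of these cells are comparable, say $u\preceq u'$. Let $\Pi$ and $\Pi'$ be their sheets. Each vertex of $\Pi\cap\Pi'$ other than a cone point determines a pair $(v,v')$. Two such vertices give equal or adjacent pairs if they are joined in $\Pi\cap\Pi'$ by an edge, or by two edges through a cone point. Since $\Pi\cap\Pi'$ is connected, $v^+\subset v'^+$ at all these vertices.

Consider the link at one of them, lying over the simplex $\sigma$. A vertex of the link of $\Pi'$ which is not in the link of $\Pi$ is a face of $\sigma$ that meets $v'$ but not $v$. As $v^+\subset v'^+$, this face is disjoint from $v^+$. By fullness, $\Pi'$ lies locally in the closed negative side of $\Pi$.

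The same holds at a cone point of $\Pi\cap\Pi'$. There the two level curves intersect, so each component of their difference ends at a common vertex, where the previous paragraph applies. Every component of $\Pi'\setminus\Pi$ is adjacent to $\Pi\cap\Pi'$, so all of $\Pi'$ lies in the closed negative side of $\Pi$.

The positive side of $\Pi$ is therefore a connected set disjoint from $\Pi'$. Near $z$ it meets the positive side of $\Pi'$, in the direction of a vertex in $u^+$. So it is contained in that side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:hyp}]
(1) Take $\Lambda=1$. The intersection of a sheet with $\widetilde M$ is embedded and simply connected, and it meets each boundary plane in at most one line. So these intersections are the planes of an essential surface of slope $s$. We first perturb them so that planes with nested sides become disjoint or equal.

Triangulate $M$ so that the closed positive sides are full subcomplexes of $\widetilde M$. Let $\mathcal H$ consist of their vertex sets and the complements of these sets. For $A\in\mathcal H$ and a vertex $x\in A$, let $g_A(x)$ be the number of $A'\in\mathcal H$ with $x\in A'\subset A$. It is finite by local finiteness. For $x\notin A$, put $g_A(x)=-g_{A^c}(x)$. Extend linearly.

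If $A\subsetneq A'$, then $g_A<g_{A'}$ everywhere. The zero set of $g_A$ is the frontier of a regular neighborhood of a closed positive side, so it is isotopic to the original plane, equivariantly under the stabilizer of that side. By Lemma~\ref{L:sheets}, among any $n+1$ distinct zero sets two are disjoint. Take one with nonempty boundary, and divide it by its stabilizer. The result is an essential surface of slope $s$ with the $(n+1)$--plane property.

It remains to embed the boundary. The boundary lines give embedded essential circles in the flat cylinder $T/\langle s\rangle$. Smooth them and apply the curve shortening flow. Each circle stays embedded and its curvature tends to zero \cite{Gr}, and disjoint circles stay disjoint by the maximum principle. After a finite time, all the circles are graphs over the $s$--direction. Move each graph linearly to its mean height, and then perturb the heights to be distinct. All of this can be done $P$--equivariantly, and it keeps disjoint circles disjoint. Adding its trace in a collar of $\partial M$ gives the required surface.

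(2) Exclude the finitely many $s$ for which $M(s)$ is not hyperbolic with geodesic core. Then $\Lambda=\ns$ meets $P$ in $\langle s\rangle$, and $\Gamma=\pi_1M(s)$ acts cocompactly on $H_\Lambda$. We use the cubical metric, which is Gromov hyperbolic because it is bi-Lipschitz to the CAT($-1$) metric.

The sheets and the hyperplanes of $H_\Lambda$ define walls on a generic $\Gamma$--orbit. Let $X$ be the dual CAT(0) cube complex. If two sheets meet only in a cone point, each lies in a closed side of the other, so they do not cross. Hence $\dim X\le n+3$ by Lemma~\ref{L:sheets}.

A nontrivial element of $\Gamma$ either has an axis in $H_\Lambda$ or is conjugate to a nonzero power of the core. In the first case, its orbits cross unboundedly many hyperplanes. In the second, they cross unboundedly many sheets. So $\Gamma$ acts freely on $X$.

For a hyperbolic group, the cube complex dual to finitely many orbits of walls is cocompact if each wall is cocompact under a quasiconvex stabilizer \cite{S2,HW}. Let $\Pi$ be a sheet or a hyperplane. It is a convex topological plane on which its stabilizer acts freely and cocompactly. Suppose that this surface group is not quasiconvex. By the theorem of Bonahon and Thurston \cite{Bo}, it then has a finite index subgroup that is normal in a finite index subgroup $\Gamma_0<\Gamma$.

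Each $g\Pi$ with $g\in\Gamma_0$ is then at finite Hausdorff distance from $\Pi$. Since $g\Pi$ is a union of geodesic lines, hyperbolicity makes this distance uniformly bounded. So $H_\Lambda$ lies in a bounded neighborhood of $\Pi$. But $H_\Lambda$ has no free faces, so a geodesic leaving $\Pi$ extends to a ray, along which the convex function $d(\cdot,\Pi)$ is unbounded. This contradiction proves that the action is cocompact.
\end{proof}

\section{Surfaces with long slopes}\label{S6}

\begin{proposition}\label{P:long}
There is a manifold $W$ as in section~\ref{S5} such that, for every slope $s$ with $|s|$ large, some $S\to W$ has straight boundary of slope $s$ and width at most
\[
(\log|s|)^{2/3}\exp\bigl(O(\sqrt{\log\log|s|}\,)\bigr).
\]
\end{proposition}

The manifold $W$ will be a $3$--torus with a solid torus removed. We first embed a surface of slope $s$ in a chain of $O(\log|s|)$ standard pieces immersed in $\R^3$. This alone would give width $O(\log|s|)$. We then enlarge the chain and add ridges to the surface, whose heights record the position along the chain. The ridges make many cells from different pieces comparable. All implied constants in this section are independent of $s$.

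Let $\T=\R^2/\Z^2$.

\begin{lemma}\label{L:bord}
Let $O\subset\R^3$ be open and let $E$ be a closed oriented surface. Let $\iota\colon E\to O$ be an immersion and $\theta\colon E\to\T$ a map, with $(\iota,\theta)_*[E]=0$ in $H_2(O\times\T;\Q)$. Then a positive number of copies of $E$, together with some spheres, bound a compact oriented $3$--manifold over which $\theta$ extends, and over which $\iota$ extends as an orientation preserving immersion into $O$.
\end{lemma}

\begin{proof}
Thicken $\iota$ to an immersion of a collar. This gives $E$ a stable framing. By the theorems of Pontryagin--Thom and Serre, framed bordism is rationally isomorphic to homology. So some multiple of $E$ bounds a stably framed manifold $Y$ over $O\times\T$. Since $SO/SO(3)$ is $2$--connected, the framing of the collar extends to a framing of $Y$.

Remove an interior point from each component of $Y$. The relative Smale--Hirsch theorem for open manifolds \cite[\S7.2]{EM} says that a formal immersion which is genuine near a closed set is homotopic to an immersion relative to that set, provided that every component of the complement of the set has an exit to infinity. We apply this to the collar, and then remove small open balls around the punctures.
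\end{proof}

Let $d=(1,1,1)$. Choose an open ball $\Omega\subset\R^3$ containing an oriented torus $T_0$ and its translate $T_0+d$. Choose a solid torus $V$, made of unit cubes, so far in the direction $-d$ that all coordinates on $V$ are smaller than all coordinates on $\Omega$ by at least $1$. Orient $\partial V$ as the boundary of its exterior. Fix homeomorphisms $\theta_0\colon T_0\to\T$ and $\theta_1\colon\partial V\to\T$ of opposite degrees. Let $\mathcal G$ consist of the matrices
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}2&0\\0&1/2\end{pmatrix}
\]
and their inverses. Lemma~\ref{L:bord} provides the following immersed \emph{pieces}, each with a map $\theta$ to $\T$. We do not list their spherical boundary components.
\begin{enumerate}
\item A piece $Y_0$ in $\R^3\setminus\operatorname{int}V$. It is bounded by copies of $T_0$, on which $\theta=\theta_0$, and by copies of $\partial V$, on which $\theta=\pm\theta_1$.
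\item For each $G\in\mathcal G$, a piece $Y_G$ in $\Omega$. It is bounded by copies of $-T_0$, on which $\theta=2\theta_0$, and by copies of $T_0+d$, on which $\theta$ is the translate of $(2G)\theta_0$.
\item A piece $Y_\infty$ in $\Omega$. It is bounded by copies of $-T_0$, on which $\theta$ is $\theta_0$ followed by projection to the first coordinate circle.
\end{enumerate}
In (2) and (3), the hypothesis of the lemma only asks that the total degree of $\theta$ be zero, which it is.

For (1), take $O=\R^3\setminus V$. Let $E$ consist of two copies each of $T_0$, of a torus parallel to $\partial V$, and of a large sphere. Use $\theta_1$ and $-\theta_1$ on the two parallel tori, and constant maps on the spheres. In the K\"unneth decomposition, the $H_2(O)$ component vanishes because of the spheres. The $H_2(\T)$ component vanishes because the degrees cancel. The $H_1(O)\otimes H_1(\T)$ component vanishes because $\theta_1$ and $-\theta_1$ cancel and $T_0$ lies in a ball. Afterwards we add the collars that reach $\partial V$.

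By taking disjoint copies of the pieces, we may assume that the number of copies of $T_0$ is the same throughout.

\begin{lemma}\label{L:chain}
Let $\phi\in H^1(\partial V;\Z)$ be a primitive class vanishing on $s$. There are $G_1,\dots,G_K\in\mathcal G$, with $2\le K=O(\log|s|)$, such that the immersed manifold
\[
Y=Y_0\cup Y_{G_1}\cup(Y_{G_2}+d)\cup\dots\cup(Y_{G_K}+(K-1)d)\cup(Y_\infty+Kd),
\]
glued along the copies of $T_0+jd$, carries a class in $H^1(Y;\Z)$ whose restriction to each copy of $\partial V$ is a nonzero multiple of $\phi$.
\end{lemma}

\begin{proof}
Write $\phi=\theta_1^*u$, where $u\in H^1(\T;\Z)$ is a row vector. Conjugation by the diagonal matrix in $\mathcal G$ multiplies the entry $a$ of $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ by $4$. So for an integer $a\ne0$, this matrix is a product of $O(\log(|a|+1))$ elements of $\mathcal G$. The Euclidean algorithm now gives a product of length $K=O(\log|s|)$ such that $uG_1\cdots G_K$ is a multiple of $(1,0)$.

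Take the class $\theta^*u$ on $Y_0$, the class $\frac12\theta^*(uG_1\cdots G_{j-1})$ on the $j$th middle piece, and the class $\theta^*(uG_1\cdots G_K)$ on the last piece. They agree on the gluing tori. By the Mayer--Vietoris sequence they come from a rational class on $Y$, and we clear denominators.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:long}]
Triangulate $\R^3$ in the standard way, with six tetrahedra around the main diagonal of each unit cube. Distances are taken in the sup norm, and are pulled back to $Y$.

Scale the whole picture by a fixed large integer, so that the $100$--neighborhoods of the boundary spheres of the pieces lie in disjoint collars, away from the other boundary components. After an integer translation along $d$, there are positive integers $a$ and $m$ such that
\[
Y_0\text{ maps into }(-m,0)^3,\qquad V\subset(2-m,-a-2)^3,
\]
and all the other pieces map into $(-a,\infty)^3$. Put
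\[
W=\bigl(\R^3\setminus\operatorname{int}(V+m\Z^3)\bigr)/m\Z^3 .
\]
None of this depends on $s$. Every point of $\R^3$ has $O(1)$ preimages in $Y$. The coordinates on $Y$ are $O(K)$, and the three coordinates of any point of $Y$ differ by at most a fixed integer $e$.

The unit cubes that lift to $Y$ cover it, except near the spheres. Represent the class of Lemma~\ref{L:chain} by an integer cocycle on this complex. Choose the cocycle to vanish within distance $100$ of the spheres, and to be a multiple of $d\psi$ on each copy of $\partial V$, with $\psi$ as in section~\ref{S5}. We regard it as an integer function $h$ on the vertices, defined locally up to an additive constant.

Let $k$ be the least positive integer such that $2^{k^2}$ exceeds all coordinates on $Y$ by more than $e+10$. Then
\begin{equation}\label{E:k}
k=O(\sqrt{\log K}),\qquad 2^{k^2}\le K\,2^{O(k)} .
\end{equation}
Put $B=2^k$, $\lambda=10m$, $\mu=100\lambda B$ and $L=2^k\mu$. Note that $L=2^{O(k)}$.

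Stretch the picture by multiplying every positive coordinate by $L$. Give each new vertex the value of $h$ at the old vertex obtained by rounding its positive coordinates down to multiples of $L$. This does not change $Y_0$. In the positive octant, $h$ is now constant on the half-open cubes of the lattice $L\Z^3$.

Next we add the ridges. For an integer $r$ not divisible by $2^k$, call $r\mu\in\R$ a \emph{mark}. Its \emph{label} is the exponent $j\in\{0,\dots,k-1\}$ of the largest power of $2$ dividing $r$. If the mark lies in $[iL,(i+1)L]$ with $i\ge e+10$, its \emph{height} is $\lambda$ times the $j$th digit of $i$ in base $B$. All other marks have height zero. Define
\[
g(x)=\sum_{\text{marks }p}\max\{0,\ \operatorname{height}(p)-|x-p|\},\qquad
\rho(x_1,x_2,x_3)=g(x_1)+g(x_2)+g(x_3).
\]
Each term of $g$ is supported within $\mu/100$ of its mark. So $\rho$ is $3$--Lipschitz, and $0\le\rho\le3\mu/100$.

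For a vertex $v$ in the positive octant, let $[v]$ be the nearby vertex obtained by rounding each coordinate down to a multiple of $m$, and set
\[
\bar h(v)=\max\{h(w):|w-[v]|\le\rho([v])\}.
\]
Set $\bar h=h$ outside the positive octant, and also near the spheres, where $h$ is locally constant. Let $S\subset Y$ be the union of the half-integer level sets of the linear extension of $\bar h$, co-oriented towards larger values. It is a compact embedded normal surface in $Y$.

The piece $Y_0$ meets no translate of $V$ by $m\Z^3$ other than $V$ itself. The other pieces can meet only translates in the positive octant. Each such translate lies, together with its $1$--neighborhood, inside a cube of the lattice $m\Z^3$, where $\bar h$ is locally constant. Hence $S$ misses these translates. So $S$ projects to an immersed normal surface in $W$ with straight boundary of slope $s$.

It remains to bound the width. Two cells in the same simplex of $Y$ are comparable. Indeed, they lie in two levels of $\bar h$, and adjacencies of both kinds preserve this situation and the difference of the levels.

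For a cell in a simplex $\sigma$ of $Y$, let $v$ be the least vertex of $\sigma$, and call $i=\lfloor v_1/L\rfloor$ the \emph{index} of the cell. The cells of index less than $2e+20$ lie in $O(L^3)$ simplices, and we use one class for each of these simplices.

Consider a cell of larger index. The function $h$ is not constant within distance $\mu/2$ of $v$. So some coordinate of $v$ is within $\mu/2$ of a multiple of $L$. Also $v$ is far from the spheres, so the ball of radius $5L$ about $v$ lifts to $Y$. On this ball, normalize the additive constant so that our cell lies in the level $1/2$, and let $U$ be the set of vertices with $h>0$. A vertex $w$ near $v$ is on the positive side of this level exactly when
\begin{equation}\label{E:side}
\operatorname{dist}([w],U)\le\rho([w]).
\end{equation}
The \emph{type} of the cell consists of:
\begin{enumerate}
\item[(i)] the image of $\sigma$ in $\R^3$, translated by $-iLd$;
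\item[(ii)] the number of $\sigma$ among the $O(1)$ simplices of $Y$ with the same image, in some fixed numbering;
\item[(iii)] the part of $U$ within $3L$ of $v$, translated by $-iLd$;
\item[(iv)] the vector of digits of $i+c$ minus the vector of digits of $i$, for each $|c|\le e+5$.
\end{enumerate}
There are $O(L^3)$ choices for (i). Given (i), there are $O(1)$ choices for (ii) and (iii), since $U$ is a union of cubes of side $L$. Item (iv) is determined by the carries in boundedly many additions and subtractions. So there are $2^{O(k)}$ types.

Fix a type. For each label $j$, the marks with that label cut $\R$ into half-open intervals of length $2^{j+1}\mu\le L$. The midpoint of such an interval is either a multiple of $L$ or a mark with a label larger than $j$. All other marks in its interior have labels smaller than $j$.

Consider the three intervals of this kind that contain the coordinates of $v$. Join $j$ to $j'$ if the midpoint of one of them is a mark with label $j'$. One of the three midpoints is a multiple of $L$, so $j$ is joined to at most two larger labels. Coloring the labels in decreasing order, we obtain a proper $3$--coloring of this graph. Thus there is a set $J$ of at least $k/3$ labels, no two of which are joined. We choose one such $J$ for each type.

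\begin{claim*}
Two cells of the same type are comparable if their indices $i$ and $i'$ have the same digits outside $J$.
\end{claim*}

\begin{proof}[Proof of the claim]
If $i=i'$, the cells lie in the same simplex of $Y$. Otherwise let $j\in J$ be the smallest label at which the digits differ, and suppose that $i'$ has the larger digit there.

Translate the neighborhood of the second cell by $(i-i')Ld$, which lies in $m\Z^3$. Both cells now lie in the same simplex of $\R^3$. Within $2L$ of $v$, the two surfaces are given by \eqref{E:side} with the same $U$, but with two functions $\rho$ and $\rho'$. By (iv), the two heights at a nearby mark with label $l$ differ by $\lambda$ times the difference of the $l$th digits of $i'$ and $i$.

Let $I$ be the closed box around $v$ formed by the three intervals for the label $j$. The two heights agree at every mark interior to these intervals. For labels smaller than $j$ this holds by the choice of $j$, and for the midpoints it holds because their labels are not in $J$. At the endpoints, the second height exceeds the first by at least $\lambda$. Hence
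\[
\rho'([w])\ge\rho([w])
\]
for all vertices $w$ within distance $1$ of $I$, and
\[
\rho'([w])\ge\rho([w])+\lambda-m=\rho([w])+9m
\]
for all vertices $w$ within distance $1$ of $\partial I$.

Suppose that a simplex meeting $\partial I$ is cut by the first surface. It has a vertex $w$ satisfying \eqref{E:side}. For each of its vertices $w'$ we have $|[w]-[w']|\le m$, and so
\[
\operatorname{dist}([w'],U)\le\rho([w])+m\le\rho([w'])+4m\le\rho'([w']).
\]
Thus the simplex lies entirely on the positive side of the second surface, and is not cut by it. So a sequence of adjacencies starting from our pair never reaches $\partial I$. It does not reach $\partial S$ either, since $\partial S\subset Y_0$. Inside $I$, the inequality $\rho'\ge\rho$ shows that the positive side of the first surface is contained in that of the second.
\end{proof}

By the claim, the cells of each type fall into at most $B^{2k/3}$ classes of pairwise comparable cells. By \eqref{E:k}, the width of $S$ is at most
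\[
2^{O(k)}\bigl(2^{k^2}\bigr)^{2/3}\le K^{2/3}\exp\bigl(O(\sqrt{\log K}\,)\bigr).
\]
Since $K=O(\log|s|)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $W$ from Proposition~\ref{P:long}, and let $M$ be the manifold given by Proposition~\ref{P:hyp}, with any triangulation. The lengths of a slope in $\partial M$ and in $\partial W$ differ by a bounded factor. Both assertions now follow from the two propositions, after increasing $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} E.\,M. Andreev, \emph{On convex polyhedra in Lobachevskii spaces}, Mat. Sb. 81 (1970) 445--478.

\bibitem{B} M. Baker, \emph{On boundary slopes of immersed incompressible surfaces}, Ann. Inst. Fourier 46 (1996) 1443--1449.

\bibitem{Be} I. Belegradek, \emph{Aspherical manifolds with relatively hyperbolic fundamental groups}, Geom. Dedicata 129 (2007) 119--144.

\bibitem{BW} N. Bergeron, D.\,T. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012) 843--859.

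\bibitem{Bo} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986) 71--158.

\bibitem{Br} M.\,R. Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. 127 (1999) 2143--2146.

\bibitem{BH} M.\,R. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer (1999).

\bibitem{CD} R. Charney, M. Davis, \emph{Strict hyperbolization}, Topology 34 (1995) 329--350.

\bibitem{CN} I. Chatterji, G. Niblo, \emph{From wall spaces to CAT(0) cube complexes}, Internat. J. Algebra Comput. 15 (2005) 875--885.

\bibitem{DJW} M. Davis, T. Januszkiewicz, S. Weinberger, \emph{Relative hyperbolization and aspherical bordisms}, J. Differential Geom. 58 (2001) 535--541.

\bibitem{DW} A. Dress, W. Wenzel, \emph{Valuated matroids}, Adv. Math. 93 (1992) 214--250.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$--principle}, Amer. Math. Soc. (2002).

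\bibitem{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006) 1--211.

\bibitem{Ga} E.\,R. Gansner, \emph{Acyclic digraphs, Young tableaux and nilpotent matrices}, SIAM J. Algebraic Discrete Methods 2 (1981) 429--440.

\bibitem{GZ} S. Garoufalidis, C.\,K. Zickert, \emph{The symplectic properties of the $\mathrm{PGL}(n,\mathbb C)$--gluing equations}, arXiv:1310.2497.

\bibitem{Gr} M. Grayson, \emph{Shortening embedded curves}, Ann. of Math. 129 (1989) 71--111.

\bibitem{GK} C. Greene, D.\,J. Kleitman, \emph{The structure of Sperner $k$--families}, J. Combin. Theory Ser. A 20 (1976) 41--68.

\bibitem{Gu} A. Guilloux, \emph{Representations of 3--manifold groups in $\mathrm{PGL}(n,\mathbb C)$ and their restriction to the boundary}, arXiv:1310.2907.

\bibitem{HRW} J. Hass, J.\,H. Rubinstein, S. Wang, \emph{Boundary slopes of immersed surfaces in 3--manifolds}, J. Differential Geom. 52 (1999) 303--325.

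\bibitem{HS} J. Hass, P. Scott, \emph{Homotopy equivalence and homeomorphism of 3--manifolds}, Topology 31 (1992) 493--517.

\bibitem{Ha} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982) 373--377.

\bibitem{HW} G.\,C. Hruska, D.\,T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014) 453--506.

\bibitem{KM} J. Kahn, V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012) 1127--1190.

\bibitem{Ka} J. Kamnitzer, \emph{Hives and the fibres of the convolution morphism}, arXiv:0705.1698.

\bibitem{KTW} A. Knutson, T. Tao, C. Woodward, \emph{A positive proof of the Littlewood--Richardson rule using the octahedron recurrence}, arXiv:math/0306274.

\bibitem{KO} R. Kropholler, C. O'Donnell, \emph{Groups with arbitrary cubical dimension gap}, arXiv:1912.05055.

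\bibitem{Li} T. Li, \emph{Boundary curves of surfaces with the 4--plane property}, Geom. Topol. 6 (2002) 609--647.

\bibitem{Ma} J. Maher, \emph{Virtually embedded boundary slopes}, arXiv:math/9901041.

\bibitem{O} U. Oertel, \emph{Boundaries of $\pi_1$--injective surfaces}, Topology Appl. 78 (1997) 215--234.

\bibitem{RS} J.\,H. Rubinstein, M. Sageev, \emph{Intersection patterns of essential surfaces in 3--manifolds}, Topology 38 (1999) 1281--1291.

\bibitem{S1} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995) 585--617.

\bibitem{S2} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997) 377--389.

\bibitem{Th} W.\,P. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982) 357--381.

\end{thebibliography}

\end{document}
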